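# The Fourier transform on the symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that the Fourier transform on the symmetric group $S_n$ can be computed with $O(n^{9/8+\varepsilon}\,n!)$ arithmetic operations. The best published bound, due to Maslen, is $O(n^2\,n!)$. The transform factorises into small Cauchy matrices whose orders are controlled by principal hooks. We reorder the factors into long tensor products, to which a recent bound for abelian Fourier transforms applies.

## 1 Introduction

This article gives a faster way to sum a function on the symmetric group against all matrix elements of its irreducible representations. Lemma 2.1 uses an identity from Cherednik's fusion procedure [4], in which a matrix element is a value of an ordered product of rational functions. Grime [11] organised this product by the principal hooks of a Young diagram, and reordered it to confine the singular factors to small groups. Principal hooks also appear in Lemma 2.1, where they bound the number of removable boxes.

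For a partition $\lambda$ of $n$, let $V_\lambda$ be the corresponding irreducible representation of $S_n$. It has an orthonormal *Young basis* $v_T$, labelled by the standard tableaux of shape $\lambda$. We regard a tableau as an increasing chain of diagrams. The *content* of the box $(i,j)$ is $j-i$. If $c_i$ is the content of the box containing $i$ in $T$, then $s_i=(i,i+1)$ acts by
$$s_iv_T=r^{-1}v_T+\sqrt{1-r^{-2}}\;v_{s_iT},\qquad r=c_{i+1}-c_i, \tag{1}$$
see [17]. The *Fourier transform* sends $\varphi:S_n\to\mathbb C$ to the $n!$ numbers
$$\sum_{g\in S_n}\varphi(g)\,(v_S,gv_T),$$
where $S$ and $T$ are standard tableaux of equal shape.

For a matrix $M$, let $L(M)$ be the least number of operations $(z,z')\mapsto az+bz'$ in a straight-line program which multiplies a vector by $M$. As is usual in this subject, the constants $a,b\in\mathbb C$ are arbitrary and precomputed. Counting additions and multiplications separately changes $L(M)$ by a factor of at most three.

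Abelian groups $G$, and more generally supersolvable groups [2], have Fourier transforms of cost $O(|G|\log|G|)$. It is a long-standing problem how close $S_n$ comes to this. Early algorithms were given by Diaconis and Rockmore [6] and by Clausen [5], who obtained $O(n^3\,n!)$. In 1998 Maslen [14] reduced this to $O(n^2\,n!)$. The later general theory of Maslen, Rockmore and Wolff [15] recovers the same bound.

For abelian groups there has been recent progress. The preprints [18] found a saving for tensor powers of a fixed matrix, and used it to go below $N\log N$ for the cyclic group of order $N$. We need the following stronger result. Put $\omega=e^{2\pi i/3}$ and $W=(\omega^{jk})_{0\leqslant j,k\leqslant2}$.

**1.1** *For every $\theta>1/2$ we have*
$$L(W^{\otimes k})=O(3^kk^\theta). \tag{2}$$

We take this statement from Tomar [19, proof of Corollary 5.8(a)], where it is quoted, over $\mathbb Z[1/3,\omega]$, from Theorem 5.1 of reference 81 of that paper. We do not reprove it. All our other inputs are classical. Our result is the following.

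**Theorem 1.2** *Suppose that (2) holds for a given $\theta$ with $1/2\leqslant\theta\leqslant1$. Then the Fourier transform on $S_n$ and its inverse can each be computed with*
$$O\big(n^{3(1+\theta)/4}(\log n)^8\,n!\big)$$
*operations. Hence, by 1.1, $O(n^{9/8+\varepsilon}\,n!)$ operations suffice for every $\varepsilon>0$.*

In particular, the same number of operations suffices to multiply an element of $\mathbb CS_n$ by any fixed central element: transform, rescale, and transform back. The theorem does not reach $O(|G|\log|G|)$, which remains open for $S_n$. It concerns exact arithmetic, and we make no claim about numerical stability.

To motivate the proof, note that (2) applies to tensor products, whereas Maslen's algorithm treats one coset level after another. We first spread the transform over an $n\times n$ board. At each cell almost all coordinates are merely relabelled. The remaining ones, which we call singular, form a proportion $O(n^{-1/2})$, because a diagram has at most $\sqrt n$ principal hooks. A tile of side about $n^{1/4}$ therefore contains a bounded amount of work per coordinate, and the $n^{3/4}$ tiles along a diagonal act on different tensor factors.

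The difficulty is that the work inside a tile forms long dependent chains. We split each singular factor into three, so that the long chains pass only through the small middle parts. The outer parts can then be done in $O(\log n)$ rounds per tile, apart from a negligible set of coordinates.

Several ingredients are borrowed. The board is a linear version of Fomin's growth diagram [7], and reading it row by row gives the coset recursion of [5, 14]. Probabilistic local rules closely related to ours appear in Aigner and Frieden [1]. The plan of factorising each tensor factor in place, with borrowed registers, and running the factorisations together is that of [18] for cyclic groups. Computing with borrowed registers goes back to Ben-Or and Cleve [3]. The splitting and reordering in Propositions 2.6 to 2.10 are what make this plan effective for $S_n$.

## 2 Factorising the Fourier Transform

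Let $\mu$ be a diagram with $m$ boxes. Write $X(\mu)$ and $Y(\mu)$ for the sets of contents of its addable and removable boxes. These sets are disjoint, and $|X(\mu)|=|Y(\mu)|+1$. We write $\mu+x$ and $\mu-y$ for the resulting diagrams, and put
$$p_\mu(x)=\frac{\dim V_{\mu+x}}{(m+1)\dim V_\mu}.$$

Take a standard tableau $\Lambda$ of shape $\mu$, with contents $c_1,\dots,c_m$. Put
$$F_\Lambda=\sum_{g\in S_m}(v_\Lambda,gv_\Lambda)\,g,\qquad f_{pq}(u,v)=1-\frac{(pq)}{u-v},\qquad J=\sum_{p=1}^m(p,m+1).$$
The last stage of the fusion procedure involves one auxiliary parameter $u$. In the form given by Molev [16] it reads
$$F_\Lambda\, f_{1,m+1}(c_1,u)\cdots f_{m,m+1}(c_m,u)=H_\mu(u)\,F_\Lambda\,(u-J)^{-1}, \tag{3}$$
where
$$H_\mu(u)=u\prod_{p=1}^m\Big(1-\frac1{(u-c_p)^2}\Big).$$

**Lemma 2.1** *We have $|Y(\mu)|\leqslant2\sqrt m$. If $x,y$ are distinct elements of $X(\mu)$, then*
$$p_{\mu+y}(x)\big(1-(x-y)^{-2}\big)=p_\mu(x). \tag{4}$$

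**Proof.** The element $(\dim V_\mu/m!)F_\Lambda$ is the primitive idempotent attached to $\Lambda$. So the branching rule gives $F_\Lambda=\sum_xp_\mu(x)F_{\Lambda+x}$, and $F_{\Lambda+x}J=xF_{\Lambda+x}$. The unit element has coefficient 1 in each $F_{\Lambda+x}$ and in the left hand side of (3). Comparing these coefficients yields Kerov's formula [13],
$$\frac1{H_\mu(u)}=\sum_{x\in X(\mu)}\frac{p_\mu(x)}{u-x}.$$
Taking residues at $x$ in $H_\mu^{-1}=(1-(u-y)^{-2})H_{\mu+y}^{-1}$ gives (4).

Suppose $\mu$ has $d$ principal hooks, that is, hooks with corner on the main diagonal. Then $d^2\leqslant m$. Let the $k$th of them have contents $-b_k,\dots,a_k$. The product telescopes along each hook, so
$$H_\mu(u)=u\prod_{k=1}^d\frac{(u-a_k-1)(u+b_k+1)}{(u-a_k)(u+b_k)}.$$
Hence $|X(\mu)|\leqslant2d+1$. ∎

Define a square matrix $C_\mu$, with rows labelled by $X(\mu)$ and columns by $\{*\}\cup Y(\mu)$, by
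$$(C_\mu)_{x*}=\sqrt{p_\mu(x)},\qquad (C_\mu)_{xy}=\sqrt{\frac{p_\mu(x)}{p_{\mu-y}(y)}}\;\frac1{x-y}.$$
Up to scaling, it evaluates a function $w_*+\sum_yw_y/(u-y)$, with the poles of the fusion product, at the points of $X(\mu)$. A non-zero function of this form has at most $|Y(\mu)|$ zeros. Therefore $C_\mu$ is invertible.

**Example 2.2** The diagram $\mu=(3,3,2)$ has two principal hooks, and $H_\mu(u)=u(u^2-9)/(u^2-1)$. With rows $3,0,-3$ and columns $*,1,-1$ we find
$$C_\mu=\frac13\begin{pmatrix}2&2&1\\1&-2&2\\2&-1&-2\end{pmatrix}.\qquad ∎$$

Now take an $n\times n$ board of *cells*, with columns numbered from the left and rows from the bottom. A *path* joins its upper left corner to its lower right corner by unit steps right and down. It has one right step for each column and one down step for each row.

A *state* on a path consists of non-attacking rooks on cells above the path, together with a diagram at every vertex of the path, subject to the following rules.

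- The first and last diagrams are empty.
- A right step leaves the diagram unchanged if its column contains a rook, and otherwise adds one box.
- A down step leaves the diagram unchanged if its row contains a rook, and otherwise removes one box.

The states on the lowest path are the permutations $g$, with a rook in column $g(j)$ of row $j$. The states on the highest path are the pairs $(S,T)$ of standard tableaux of equal shape. Here $S$ is read along the top and $T$ up the right side.

A *flip* moves the path across one cell, replacing the steps down, right by right, down. Denote the diagrams at the corners of this cell by
$$\begin{matrix}\mu&\lambda\\ \kappa&\nu\end{matrix}$$
so that $\kappa$ lies on the old path and $\lambda$ on the new one. The *surroundings* of an old or new state consist of all its data except $\kappa$, $\lambda$ and a possible rook on this cell. Call the cell *singular* if $\mu=\nu$ and no rook of the surroundings lies in its row or column.

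We attach a linear map to the flip, treating each choice of surroundings separately.

- If the cell is not singular, there is one old state and one new state, with $\kappa=\mu\cap\nu$ and $\lambda=\mu\cup\nu$. We send the first to the second.
- If the cell is singular, an old state has either a rook on the cell, labelled $*$, or $\kappa=\mu-y$. A new state has $\lambda=\mu+x$. We apply $C_\mu$ to these coordinates, and call this copy of $C_\mu$ a *gate*.

It follows that every path carries $n!$ states. Moreover,
$$\text{every flip contains exactly }(n-1)!\text{ gates.} \tag{5}$$
Indeed, gates correspond to old states with a rook on the cell. Deleting its row and column identifies these with the states on a path of the smaller board.

**Proposition 2.3** *The product of all $n^2$ flips, in any admissible order, sends $g$ to*
$$\sum_\lambda\sum_{S,T}\sqrt{\frac{\dim V_\lambda}{n!}}\;(v_S,gv_T)\,(S,T).$$

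**Proof.** Two flips available at the same time lie in different rows and columns, and neither alters data used by the other. So they commute, and the product is independent of the order. We proceed row by row.

Let $g_j\in S_j$ have the same relative order as $g(1),\dots,g(j)$. We claim that after $j$ rows the formula holds for $g_j$, with the rooks of the higher rows left in place. In row $j$ we may ignore the columns containing these rooks, since their flips only carry the diagrams along. Number the other columns $1,\dots,j$, and let the rook of row $j$ be in column $a$. Then $g_j=s_as_{a+1}\cdots s_{j-1}g_{j-1}$.

Let $\kappa_0,\dots,\kappa_j$ be the diagrams below the row and $\lambda_0,\dots,\lambda_j$ those above it. We have $\kappa_{a-1}=\kappa_a$, so the two chains define tableaux $S'$ and $S$ with $j-1$ and $j$ boxes. A non-zero transition requires $\lambda_i=\kappa_i$ for $i<a$, and $\lambda_i=\kappa_i+x_i$ for $i\geqslant a$.

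Cell $a$ contributes $\sqrt{p_{\kappa_a}(x_a)}$. For $i>a$, let $m_i$ be the matrix element of $s_{i-1}$ which replaces $\kappa_i$ by $\lambda_{i-1}$ between $\kappa_{i-1}$ and $\lambda_i$. Then cell $i$ contributes
$$m_i\sqrt{p_{\kappa_i}(x_i)/p_{\kappa_{i-1}}(x_{i-1})}.$$
Indeed, if $\lambda_{i-1}=\kappa_i$ then $m_i=1/(x_i-x_{i-1})$, and this is the entry of the gate. Otherwise $x_i=x_{i-1}$, and the expression equals 1 by (1) and (4).

Since $s_{i-1}$ changes only the diagram with $i-1$ boxes in a chain, the product over the row is
$$\sqrt{p_{\kappa_j}(x_j)}\;(v_S,s_a\cdots s_{j-1}v_{S'+x_j}).$$
Multiplying by the coefficient for $g_{j-1}$ and summing over $S'$ proves the claim. ∎

We next describe how (2) will be used. For invertible $M$, let $L_0(M)$ be the minimum of $L(DM)$ over invertible diagonal matrices $D$. Scalars can be absorbed into later operations. So $L_0$ vanishes on monomial matrices and is subadditive for products and direct sums. Also $L(M)\leqslant L_0(M)+N$ if $M$ has order $N$.

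Think of the coordinates of a vector as *registers*. A *layer* is a family of operations $z\leftarrow z+cz'$ on disjoint pairs of registers, followed by an invertible monomial map. Its *density* is the proportion of registers lying in these pairs. The *depth* of an invertible matrix is the least number of layers whose product it is. No extra registers are allowed, since in a long tensor product they would have an exponential cost.

**Lemma 2.4** *Let $A_1,\dots,A_K$ be layers of densities $\delta_1,\dots,\delta_K$, whose tensor product has order $N$. If (2) holds, with $0<\theta\leqslant1$, then*
$$L_0(A_1\otimes\dots\otimes A_K)=O\big(N(\delta_1+\dots+\delta_K)^\theta\big).$$

**Proof.** The diagonal torus of $GL_3(\mathbb C)$ and its conjugate by $W$ generate a closed connected subgroup [12, §7.5]. Its Lie algebra contains all diagonal and all circulant matrices, and is stable under the diagonal torus. Hence it contains every matrix unit, and the subgroup is $GL_3(\mathbb C)$. Note also that $W^{-1}=W^3/9$.

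Put $Z=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Writing $Z\otimes Z$ as a product of elementary matrices, we see that it is a fixed product of monomial matrices and copies of $W\oplus1$. The $k$th tensor power of $W\oplus1$ is a direct sum of matrices $W^{\otimes j}$ with $j\leqslant k$. Thus $L_0(Z^{\otimes k})=O(2^kk^\theta)$ for even $k$. Applying one factor separately gives the same for odd $k$.

Up to monomial factors, each $A_i$ is a direct sum of copies of $Z$ and of $1$. So the tensor product is a direct sum of powers $Z^{\otimes k}$, and the mean of $k$ over all registers is at most $\sum\delta_i$. The lemma follows by concavity. ∎

Call a matrix $M$ *$\alpha$-Cauchy* if its rows and columns can be given numbers $x_i$ and $y_j$, all distinct, such that $((x_i-y_j)M_{ij})$ has rank at most $\alpha$. Then $M$ is a sum of $\alpha$ diagonally scaled copies of $(1/(x_i-y_j))$. Giving the column $*$ the number $1/2$ shows that $C_\mu$ is 2-Cauchy.

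Submatrices of an $\alpha$-Cauchy matrix are $\alpha$-Cauchy. If the submatrix $M_{11}$ is invertible, then
$$M=\begin{pmatrix}1&0\\U&1\end{pmatrix}\begin{pmatrix}M_{11}&0\\0&R\end{pmatrix}\begin{pmatrix}1&V\\0&1\end{pmatrix}, \tag{6}$$
with $U=M_{21}M_{11}^{-1}$, $V=M_{11}^{-1}M_{12}$ and $R=M_{22}-UM_{12}$. These three are also $\alpha$-Cauchy, compare [10]. To see this, write $DM-ME=GH$, where $D=\operatorname{diag}(x_i)$, $E=\operatorname{diag}(y_j)$ and $G$ has $\alpha$ columns. Then
$$\begin{aligned}
D_2U-UD_1&=(G_2-UG_1)H_1M_{11}^{-1},\\
E_1V-VE_2&=M_{11}^{-1}G_1(H_2-H_1V),\\
D_2R-RE_2&=(G_2-UG_1)(H_2-H_1V).
\end{aligned}$$

**Lemma 2.5** *Fix $\alpha$, and let $M$ be $\alpha$-Cauchy. If the shear $(z,z')\mapsto(z+Mz',z')$ acts on $m$ registers, then its depth is $O(\log^6 2m)$. If $M$ is invertible of order $m$, then its depth is $O(\log^7 2m)$.*

**Proof.** A Cauchy matrix with at most $h$ rows and columns is applied by adding the fractions $w_j/(u-y_j)$ along a binary tree, and evaluating the numerator by a remainder tree [9], [8, Chapter 10]. All denominators are precomputed. With fast polynomial multiplication, this is a linear program with $O(h\log^2 2h)$ operations in $O(\log^2 2h)$ parallel rounds, in which each value is used a bounded number of times. The same then holds for any $\alpha$-Cauchy matrix $M'$ of this size.

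Give each operation its own work register, and let it add its result to that register. Each round becomes a bounded number of layers. If the work registers initially hold a vector $w$, the outputs are $M'z'+Qw$ for some matrix $Q$. Add them to $z$ and undo the program. Then run the program without the terms that read $z'$, subtract the outputs $Qw$ from $z$, and undo it again. This adds $M'z'$ to $z$ and restores $w$, whatever $w$ was.

Now cut $M$ into submatrices with at most $h=\lfloor cm/\log^2 2m\rfloor$ rows and columns. For a small constant $c$, the registers not involved in a submatrix suffice as its work registers. There are $O(\log^4 2m)$ submatrices, and we treat them in turn. If $h=0$, then $m$ is bounded and we treat the entries one at a time. This proves the first statement.

For the second, choose an invertible submatrix $M_{11}$ of order $\lfloor m/2\rfloor$ and use (6). The two diagonal blocks act on disjoint registers, so we can treat them simultaneously by induction. ∎

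The next proposition confines to a small factor everything that must happen between the arrival of certain inputs and the departure of certain outputs.

**Proposition 2.6** *Let $C$ be an invertible 2-Cauchy matrix of order $m$, in which a total of $e$ rows and columns are marked. Then $C=C^+C^0C^-$, where*

- *$C^-$ acts only on the registers of the unmarked columns;*
- *$C^0$ acts on at most $2e$ registers, apart from a relabelling;*
- *$C^+$ acts only on the registers of the unmarked rows.*

*Each factor has depth $O(\log^7 2m)$ on the registers indicated.*

**Proof.** Let $a$ columns and $a'$ rows be marked. In the block formed by the unmarked rows and the marked columns, choose a largest invertible submatrix. Subtracting combinations of its rows from the other unmarked rows, we make the latter vanish in all marked columns. Call these rows *cleared*. At most $a$ unmarked rows are not cleared. The operation is a shear $P$ among the unmarked rows, and its block is 2-Cauchy by the remarks following (6).

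In the same way, a shear $Q$ among the unmarked columns makes all but at most $a'$ of them vanish in the marked rows. Now $P$ leaves the marked rows unchanged and $Q$ leaves the marked columns unchanged. So $M=PCQ$ has both vanishing properties. It is 6-Cauchy, since
$$DM-ME=[D,P]CQ+P(DC-CE)Q+PC[E,Q].$$

There are at least $m-e$ cleared rows and at least $m-e$ cleared columns. As $M$ is invertible, they contain an invertible submatrix $M_{11}$, possibly empty, of order at least $m-2e$. Apply (6). The marked rows of $U$ and the marked columns of $V$ are zero, and $R$ has order at most $2e$. Therefore we may take
$$C^+=P^{-1}\begin{pmatrix}1&0\\U&1\end{pmatrix},\qquad C^0=\begin{pmatrix}1&0\\0&R\end{pmatrix},\qquad C^-=\begin{pmatrix}M_{11}&0\\0&1\end{pmatrix}\begin{pmatrix}1&V\\0&1\end{pmatrix}Q^{-1}.$$
Lemma 2.5 bounds the depths. ∎

From now on $n$ is large. Put $b=\lfloor n^{1/4}/3\rfloor$ and $K=\lceil n/b\rceil$. Cut the board into a $K\times K$ array of *tiles* with sides at most $b$. By a *diagonal* we mean a line of cells or tiles running from upper left to lower right. We flip the $2K-1$ diagonals of tiles in turn, and call them *bands*.

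Fix a band. The *frame* of a state consists of its rooks outside the band, and the diagrams at those vertices which are not moved by the flips of the band. These vertices include the upper left and lower right corners of each tile.

Different tiles of a band share no row or column. Hence the states with a given frame form a Cartesian product of sets of *local states*, one set for each tile. The product of the flips of the band therefore has the form
$$\bigoplus_{\text{frames}}\ \bigotimes_{\text{tiles }\tau}B_\tau, \tag{7}$$
where the square matrix $B_\tau$ depends on the frame.

Fix a frame and a tile. Flip its cells one diagonal at a time, going from left to right within each diagonal. Local states which correspond under non-singular flips are joined into *wires*. Thus $B_\tau$ is a network of gates. A wire starts at an input of $B_\tau$ or a row of a gate, and ends at an output of $B_\tau$ or a column of a gate.

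Let $\mu_0,\nu_0$ be the diagrams at the two ends of a local state, and let $\rho$ be the intersection of all its diagrams. Define its *level* to be
$$t=|\mu_0\cap\nu_0|-|\rho|.$$
Each box counted here is removed at some down step, so $0\leqslant t\leqslant b$. A non-singular flip replaces $\mu\cap\nu$ by $\mu\cup\nu$ and leaves $\rho$ unchanged. So the level is constant along a wire.

**Lemma 2.7** *All rows of a gate have the same level $t$. At most $2b$ of its columns have level $t$, and the others have level $t+1$.*

**Proof.** Let the gate be $C_\mu$, and let $\rho_0\subseteq\mu$ be the intersection of the diagrams of its surroundings within the tile. Every row, and the column $*$, has $\rho=\rho_0$. The column $y$ has level $t+1$ if its box belongs to $\rho_0$, and level $t$ otherwise. A box of $\mu$ outside $\rho_0$ is added or removed at one of the other steps in the tile, and there are at most $2b-2$ of those. ∎

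We call $t$ the level of the gate. Mark its columns of level $t$. Mark a row whenever its wire ends at a marked column.

**Example 2.8** Take a $2\times2$ tile and $\mu=(3,3,2)$. Suppose the path runs down, right, down, right through the diagrams
$$\mu,\quad\kappa,\quad\mu,\quad(3,2,2),\quad\mu,$$
and that the first cell is singular. Its gate is the matrix of Example 2.2 and has level 1. The columns $*$ and $1$ are marked. The column $-1$ has $\kappa=(3,3,1)$ and $\rho=(3,2,1)$, so it has level 2 and is unmarked. ∎

While one diagonal of a tile is being flipped, the set of its singular cells does not change, since the data defining this set are not altered. Say that a gate has *index* $k$ if its cell is the $k$th member of this set from the left. Large levels and large indices are rare.

**Proposition 2.9** *Fix a path arising in the above process, a tile of the current band, and an integer $1\leqslant t\leqslant n/2$. At most $2^{-t}n!$ states have level at least $t$ in this tile. At most $2^{-t}n!$ states have $t$ or more singular cells on its current diagonal.*

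**Proof.** The definition of level makes sense for any segment of a path. Let $N(n,t)$ be the largest possible number of states of level at least $t$, taken over all paths and all segments with at most $b$ steps in each direction. In this argument $b$ is kept fixed.

Given such a state with $t\geqslant1$, choose a box $\beta$ of $\mu_0\cap\nu_0$ which is addable to $\rho$. Choose a maximal run of vertices in the segment whose diagrams omit $\beta$. The run is entered by a down step removing $\beta$, and left by a right step adding it.

Add $\beta$ to every diagram of the run. The results are diagrams, being unions with $\rho\cup\{\beta\}$. Now delete the two steps, together with their row and column, which contain no rooks. We obtain a state on a board of side $n-1$, of level at least $t-1$.

To recover the original state we need the two steps, for which there are at most $b^2$ choices, and the box $\beta$. This box is removable from the diagram just before the run, so by Lemma 2.1 there are at most $2\sqrt n$ choices for it. Hence $N(n,t)\leqslant2b^2\sqrt n\,N(n-1,t-1)$, and
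$$N(n,t)\leqslant(2b^2\sqrt n)^t(n-t)!\leqslant(4/9)^t\,n!.$$

For the second statement, choose $t$ cells of the diagonal, in at most $b^t$ ways. Group the states in which these cells are singular according to the data outside them. Each class has at most $(2\sqrt n+1)^t$ members. As in (5), there are $(n-t)!$ classes. The total is at most $2^{-t}n!$ for large $n$. ∎

Split every gate by Proposition 2.6. We now reorder the factors into *stages*. For $t=b,b-1,\dots,0$ in turn, do the following.

(i) In one stage, apply $C^-$ for all gates of level $t$.

(ii) For each pair $(a,k)$ with $1\leqslant a<2b$ and $1\leqslant k\leqslant b$, in lexicographic order, use one stage to apply $C^0$ for all gates of level $t$ and index $k$ on the $a$th diagonal.

(iii) In one stage, apply $C^+$ for all gates of level $t$.

**Proposition 2.10** *The factors in each stage act on disjoint sets of registers, and the product of the stages is $B_\tau$.*

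**Proof.** In the refined network the unmarked columns of a gate enter $C^-$, and the marked ones enter $C^0$. The marked rows leave from $C^0$, and the unmarked ones from $C^+$. All factors are square. So it suffices to show that every wire between two factors goes to a strictly later stage.

This is clear for wires within one gate. By Lemma 2.7, a wire from an unmarked row of a gate of level $t$ to another gate ends at an unmarked column of a gate of level $t-1$. It therefore goes from (iii) for $t$ to (i) for $t-1$.

A wire from a marked row joins the middle factors of two gates of the same level. The second gate lies on a later diagonal, or further right on the same diagonal. In the latter case it has a larger index. Thus $(a,k)$ increases. ∎

**Proof of Theorem 1.2.** By Proposition 2.6, each stage is a product of $O(\log^7n)$ layers. We use the same list of stages and the same number of layers for every tile and frame, inserting identities where necessary.

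Consider one stage of one band. For a given frame, let $\delta_\tau$ be the proportion of the registers of $B_\tau$ on which the stage acts, relabellings apart. Let the *load* $\Delta$ of the stage be the mean of $\sum_\tau\delta_\tau$, each frame being weighted by its number of states. By (7), Lemma 2.4 and concavity, the stage contributes
$$O(\Delta^\theta\,n!\log^7n) \tag{8}$$
to $L_0$.

Suppose a frame has $N$ states and $B_\tau$ has order $N_\tau$. Then each local state extends to exactly $N/N_\tau$ states of the whole board, with the other tiles left unflipped. So we may compute the contribution of a tile to a load by counting on the whole board and dividing by $n!$.

Put $t_0=\lceil20\log_2n\rceil$. Call a stage *exceptional* if its level, or its index in case (ii), is at least $t_0$. We sum $\Delta^\theta$ over all stages of all bands in three parts.

*Exceptional stages.* Such a stage acts on no more registers than its gates have rows. Applying Proposition 2.9 after each flip gives $\Delta\leqslant2n^22^{-t_0}\leqslant2n^{-18}$. There are $O(Kb^3)=O(n^{3/2})$ stages altogether, so this part is $O(1)$.

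*Other stages of types (i) and (iii).* There are $O(K\log n)$ of these, and each has $\Delta\leqslant K$. This part is
$$O(K^{1+\theta}\log n)=O(n^{3(1+\theta)/4}\log n).$$

*Other stages of type (ii).* There are $O(Kb\,t_0^2)=O(n\log^2n)$ of these. Each network has no more marked rows than marked columns. By Proposition 2.6 and Lemma 2.7, its middle factors therefore act on at most $8b$ registers per gate on average. By (5), the sum of all these loads is at most
$$8b\cdot n^2(n-1)!/n!=8bn.$$
By Hölder's inequality this part is
$$O\big((n\log^2n)^{1-\theta}(bn)^\theta\big)=O(n^{1+\theta/4}\log n).$$

Since $\theta\geqslant1/2$, we have $1+\theta/4\leqslant3(1+\theta)/4$. Summing (8) now bounds $L_0$ of the product of all flips by $O(n^{3(1+\theta)/4}(\log n)^8n!)$. By Proposition 2.3, a further $n!$ scalar multiplications give the Fourier transform.

The inverse of a layer is a layer of the same density. So reversing the stages computes the inverse transform within the same bound. Finally, taking $\theta$ close to $1/2$ in 1.1 gives the exponent $9/8+\varepsilon$. ∎
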